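\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\PP}{\mathbb P}\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}\newcommand{\cY}{\mathcal Y}
\newcommand{\fB}{\mathfrak B}

\title{Density of rational curves on fibered Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Elliptically fibered Calabi--Yau manifolds are known to contain a rational curve. We prove that, in every dimension, their rational curves are dense in the analytic topology. We also prove that rational curves are Zariski dense on every strict Calabi--Yau threefold admitting a fibration of any kind. They are analytically dense unless the general fibers are copies of one non-elliptic K3 surface. No section and no genericity are assumed.
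\end{abstract}

\maketitle

\section{Introduction}

All varieties are complex, and \emph{dense} refers to the analytic topology unless we say Zariski dense. A \emph{fibration} is a surjective morphism with connected fibers onto a normal projective variety of smaller, positive dimension.

\medskip

Fibrations are among the few general tools for studying $K$-trivial varieties, and their existence is now much better understood. Bakker, DeVleming, Filipazzi, Laza, Li, Svaldi, Wang and Zhao \cite{B+} showed that they persist under small deformations when $H^2(X,\cO_X)=0$. A proof of generalized abundance, which produces them from nef divisors, has been announced in \cite{OAI}.

One of the original reasons to look for fibrations, in the work of Wilson \cite{Wi} and Oguiso \cite{Og}, was to find rational curves. Diverio--Fontanari--Martinelli \cite{DFM} proved that an elliptic Calabi--Yau manifold contains one; see also \cite{An}. These arguments find curves over a proper closed subset of the base, so they say nothing about density. Campana--Winkelmann \cite{CW} constructed dense entire curves on elliptic Calabi--Yau threefolds. Zariski dense sets of rational curves are known in special examples, such as those of \cite{Su}; see \cite{Vo3} for the relation with Lang's conjectures.

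For K3 surfaces much more is known. After the work of Bogomolov--Tschinkel \cite{BT} on the elliptic case, Chen--Gounelas--Liedtke \cite{CGL} proved Zariski density in general. Chen--Lewis \cite{CL} proved analytic density for elliptic K3 surfaces with a non-torsion rational multisection. Our first result extends this to all dimensions.

\begin{theorem}\label{thm:A}
Let $X$ be a projective manifold with $c_1(X)=0$ and finite fundamental group. If $X$ admits a fibration whose general fiber is a curve of genus one, then the union of the rational curves is dense in $X$.
\end{theorem}

The fibration may be isotrivial, it need not be flat or have a section, and its base may be singular.

For the proof, we restrict the fibration to a rational curve in the base and then deform that curve. The resulting elliptic surface acquires a section along a Noether--Lefschetz locus. Since $K_X$ is trivial, the curve has at least as many parameters as there are conditions. We must show that the conditions are independent. We reduce this to a lower bound for the number of moduli of the surfaces, and we prove that bound using the fact that $X$ is not uniruled. Green's criterion then gives sections over a dense set of curves, and the group law spreads them along the fibers.

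\medskip

In dimension three we can treat all fibrations.

\begin{theorem}\label{thm:B}
Let $X$ be a simply connected projective threefold with $K_X\sim0$ that admits a fibration. Then the union of the rational curves is Zariski dense in $X$. It is dense, except possibly when the general fibers are all isomorphic to one K3 surface with no elliptic fibration.
\end{theorem}

In the excepted case, density would follow from density on that K3 surface, which we do not prove. For abelian surface fibrations we again look for sections, now over branched covers of the base. The independence of the conditions comes from moving the branch points.

By \cite{B+}, the hypothesis of Theorem \ref{thm:B} is open under deformation. Granting \cite{OAI}, it holds whenever $X$ has a nef divisor $D\not\equiv0$ with $D^3=0$. Neither fact is used in the proofs.

\medskip

The use of Green's criterion to produce curves on Calabi--Yau varieties follows Voisin \cite{Vo2}, and the use of the group law follows \cite{BT,CL}. The rank one tensors in Lemma \ref{lem:nondeg} are related to those of Shepherd-Barron \cite{SB}, and Lemma \ref{lem:rauch} is a form of Rauch's variational formula. We also use that the smooth locus of a klt Fano variety is rationally connected. This is due to Keel--McKernan \cite{KM} for surfaces, which suffices for threefolds $X$. In general it is proved in a recent preprint of Zheng Xu \cite{Xu}.

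\medskip

{\it Structure of the paper}. Section \ref{s2} gives a criterion for the density of sections. Theorem \ref{thm:A} is proved in Section \ref{s3}, and Theorem \ref{thm:B} in Section \ref{s4}.

\section{Sections of abelian fibrations over rational curves}\label{s2}

Write $R=\PP^1$. Let $\Sigma$ be a smooth irreducible variety and $\cY\to\Sigma\times R$ a projective morphism such that $\cY\to\Sigma$ is smooth. Assume that each fiber $Y_u$ has dimension $g+1$, and that the general fiber of $\pi\colon Y_u\to R$ is an abelian variety, with no chosen origin. We shrink $\Sigma$ whenever convenient. In particular, the fibrations form a topologically locally trivial family.

Let $\iota\colon R^\circ\hookrightarrow R$ be the locus of smooth fibers. Let $V=R^{2g-1}\pi_*\ZZ|_{R^\circ}$, which is the local system of first homology groups. For $c\in H^{g,g}(Y_u)$ put
\[
M_c\colon T_u\Sigma\longrightarrow H^{2,0}(Y_u)^\vee,\qquad M_c(v)(\eta)=\int_{Y_u}c\cup\overline\nabla_v\eta .
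\]
Here $\overline\nabla_v\eta\in H^{1,1}(Y_u)$ is the contraction of $\eta$ with the Kodaira--Spencer class of $v$. By Poincar\'e duality, choosing $c$ is the same as choosing a linear form on $H^{1,1}(Y_u)$.

\begin{proposition}\label{prop:crit}
Assume that
\begin{enumerate}
\item $H^1(Y_u,\QQ)=0$, and some class in $H^{2g}(Y_u,\ZZ)$ has degree one on the fibers;
\item $\dim H^1(R,\iota_*W)\geq 2g$ for every irreducible summand $W$ of $V_\CC$; and
\item $M_c$ is surjective for some $u$ and $c$.
\end{enumerate}
Then the union of the sections of the fibrations $Y_u\to R$ is dense in $\cY$.
\end{proposition}

\begin{proof}
\emph{Hodge classes.} Surjectivity of $M_c$ is Zariski open in $(u,c)$. So for general $u$ it holds for some real $c$. Let $h$ be the $g$-th power of a relatively ample class, of degree $k$ on the fibers. Since $M_h=0$, we may assume that $c$ has degree zero on the fibers.

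Fix a small ball $U\subset\Sigma$ around $u$. By Green's argument \cite[\S5.3.4]{Vo1}, there is an open cone in $H^{2g}(Y_u,\mathbb R)$ containing $c$, each element of which has type $(g,g)$ at some point of $U$. This cone meets the hyperplane of classes of degree one in a set containing arbitrarily large balls. By (1), it contains a set of integral classes $\gamma$ that is Zariski dense in this hyperplane.

Classes of degree zero map onto $H^1(R,\iota_*V_\CC)\subset H^1(R^\circ,V_\CC)$, by the decomposition theorem. Write $V_\CC=\bigoplus W_i^{\oplus a_i}$, where $a_i\le 2g$. A class in $H^1(R,\iota_*V_\CC)$ dies in a nonzero quotient of $V_\CC$ exactly when, for some $i$, its $a_i$ components in $H^1(R,\iota_*W_i)$ are linearly dependent. By (2) this is a proper closed condition. We may therefore choose $\gamma$ so that the image $\xi$ of $k\gamma-h$ dies in no nonzero quotient. Let $Y$ be a member over $U$ on which $\gamma$ is a Hodge class.

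\emph{A section.} Lift $\gamma$ to the Deligne cohomology $H^{2g}_{\mathcal D}(Y,\ZZ(g))$. For a smooth fiber $A$, the degree one part of $H^{2g}_{\mathcal D}(A,\ZZ(g))$ is canonically $A$. Restriction thus gives a holomorphic section $s$ over $R^\circ$.

By the hard Lefschetz and Lefschetz $(1,1)$ theorems, some multiple $N\gamma$ is the class of a $1$-cycle $C$. By (1), $V_\QQ$ has no invariants, so the intermediate Jacobian $J^{2g-1}(Y)$ maps to zero in $\operatorname{Alb}(A)$. Hence $Ns(x)$ and $C\cdot Y_x$ are Albanese equivalent for all $x\in R^\circ$. So $s$ is a branch of an algebraic multisection. It is therefore algebraic, and it extends over $R$.

\emph{Multiples.} Put $P=ks-h$. This is a section of the Albanese fibration, and the $s+mP$ with $m\in\ZZ$ are sections of $\pi$. On the universal cover of $R^\circ$, lift $P$ to a real analytic map $\widetilde P$ with values in $H_1(A,\mathbb R)$. Its monodromy cocycle represents $\xi$ \cite[\S8.2]{Vo1}.

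Suppose that $\varphi\circ\widetilde P$ is constant for a nonzero integral linear form $\varphi$. The same then holds for all monodromy translates of $\varphi$. So $\widetilde P$ is constant modulo their common kernel $V'\subsetneq V$, and $\xi$ dies in $(V/V')_\CC$. This was excluded.

Hence, for $x$ outside a set of measure zero, no $\varphi(\widetilde P(x))$ is an integer. By Kronecker's theorem, $P(x)$ then generates a dense subgroup. So the sections are dense in $Y$. As $U$ was arbitrary, the proposition follows.
\end{proof}

For surfaces we use the following consequence of known results.

\begin{lemma}\label{lem:K3}
Rational curves are dense on every projective K3 surface $S$ with a genus one fibration.
\end{lemma}

\begin{proof}
Let $h$ be an ample class, of degree $k$ on the fibers. By \cite[Theorem 1.6]{CL}, it suffices to find a rational multisection whose general point $x$ has $kx-h$ non-torsion. By \cite{CGL}, $S$ has infinitely many rational curves. Only finitely many lie in fibers, and for each $N$ only finitely many have $kx-h$ of order $N$. It remains to bound $N$.

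Such a curve gives a section of order $N$ of the Jacobian fibration after a base change by $\PP^1$. If $j$ is nonconstant, then $X_1(N)$ is rational and $N\le12$. If $j$ is constant and $N\ge5$, no nontrivial automorphism fixes a point of order $N$, so the base change is trivial. The Jacobian surface is then uniruled, which contradicts $p_g=1$.
\end{proof}

\section{Rational curves on genus one fibrations}\label{s3}

Let $X$ be a projective manifold with a nonzero holomorphic top form $\Omega$. Let $X\dashrightarrow B$ be a dominant map to a normal projective variety, whose generic fiber is a curve of genus one. Write $j\colon B\dashrightarrow\PP^1$ for the $j$-invariant.

Over each prime divisor $P\subset B$ there is a Kodaira fiber. Its weight $\beta_P$ is $0$ for the types ${}_mI_k$. For $II$, $III$, $IV$, $I_k^*$, $IV^*$, $III^*$, $II^*$ it is $\frac16,\frac14,\frac13,\frac12,\frac23,\frac34,\frac56$ respectively. Minimal Weierstrass equations in codimension one define the Hodge divisor class $\lambda_B$, and
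\[
\lambda_B\sim_\QQ\tfrac1{12}\Gamma_j+\sum\beta_PP .
\]
Here $\Gamma_j$ is a general fiber of $j$, or zero if $j$ is constant.

By Kodaira's formula, $\Omega$ defines a section of $K_B+\lambda_B$. Let $o_P\in\ZZ_{\ge0}$ be its order along $P$. The form $\Omega$ is translation invariant and square integrable. It therefore descends to a holomorphic form on a smooth projective model $J$ of the Jacobian fibration. In particular, $J$ is not uniruled.

We call $B$ \emph{admissible} if it satisfies the following conditions:
\begin{itemize}
\item $B$ is $\QQ$-factorial and klt, and $K_B$ is not pseudoeffective;
\item for each prime divisor $P\subset B$, we have $o_P=0$ and the fiber over $P$ is not multiple.
\end{itemize}
In that case $K_B+\lambda_B\sim0$. The main result of this section is the following.

\begin{proposition}\label{prop:adm}
If $B$ is admissible, then rational curves are dense in $X$.
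\end{proposition}

\subsection{Reduction to Picard number one}

\begin{proof}[Proof of Theorem \ref{thm:A}, assuming Proposition \ref{prop:adm}]
Pass to the universal cover and take the Stein factorization. We may then assume that $X$ is simply connected, that $\Omega$ has no zeros, and that $X\to B_0$ is a genus one fibration. By Kodaira's formula, $o_P=0$ and the fiber is not multiple for every prime divisor $P\subset B_0$.

On a birational model $B$ of $B_0$, put $\Theta_B=\frac1{12}\Gamma_j+\sum(\beta_P-o_P)P$. Then $K_B+\Theta_B\sim_\QQ0$. The coefficients on a log resolution are less than one, so $(B_0,\Theta_{B_0})$ is a klt pair. If $j$ is nonconstant, then $\Theta_{B_0}\neq0$, and a small $\QQ$-factorialization is admissible.

Suppose that $j$ is constant. Then every divisor $P$ over $B_0$ has discrepancy $o_P-\beta_P$. By \cite[Corollary 1.4.3]{BCHM}, there is a $\QQ$-factorial model $B$ extracting exactly the exceptional divisors of negative discrepancy. These have $o_P=0$ and $\beta_P>0$, so their fibers are not multiple. It remains to see that $\Theta_B\ne0$.

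Otherwise $B$ is canonical with $K_B\sim_\QQ0$, hence not uniruled. By \cite[Theorem 3]{KL}, $X$ is then a product $X_1\times X_2$ with $\dim X_2=\dim B$. So $X_1$ is a simply connected curve with trivial canonical class, which is absurd.
\end{proof}

We prove Proposition \ref{prop:adm} by induction on $b=\dim B$. The $K_B$-MMP extracts no divisors, so it preserves admissibility. It ends with a Mori fiber space $B\to T$ \cite{BCHM}.

If $\dim T>0$, restrict to a general fiber over $T$, take the residue of $\Omega$, and pass to a small $\QQ$-factorialization. The result is admissible, and induction applies. If $b=1$, then $X$ is birational to an elliptic K3 surface, and Lemma \ref{lem:K3} applies.

So from now on \emph{$B$ is a $\QQ$-factorial klt Fano variety of Picard number one, and $b\ge2$.}

\subsection{Variation of the elliptic surfaces}

Let $D\subset B$ be the reduced divisor of singular fibers. Let $\cE\subset T_B$ be the reflexive sheaf of vector fields that are tangent to $D$ and annihilate $j$.

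By \cite{KM,Xu}, $B_{\rm reg}$ contains a very free rational curve. Composing it with a cover, we get maps $u\colon R\to B_{\rm reg}$ for which all summands of $u^*T_B$ have degree at least two. Call a component $\Sigma$ of $\operatorname{Mor}(R,B_{\rm reg})$ \emph{positive} if it contains such a map.

For a positive component, the evaluation map to $2$-jets is smooth at such $u$. So a general $u$ avoids any given subset of codimension two and is transverse to any given divisor. Its tangencies with a given codimension one foliation are simple and lie outside any given divisor. Put $\ell=-K_B\cdot u\ge4$, so that $\dim\Sigma=\ell+b$.

\begin{lemma}\label{lem:var}
There is a positive component whose general member satisfies $h^0(u^*\cE)\le b-2$.
\end{lemma}

\begin{proof}
On a dense open subset of a positive component, consider the morphism
\[
\Phi\colon u\longmapsto(j\circ u,\ u^{-1}D).
\]
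The kernel of its differential is $H^0(u^*\cE)$.

\emph{Step 1. For general $u$ and $z\in R$, the evaluation $H^0(u^*\cE)\to\cE_{u(z)}$ is injective.}

Otherwise, generic smoothness gives a curve $C\subset\Sigma$ through $u$ along which $\Phi$ and $u(z)$ are constant. The Jacobian elliptic surfaces of the members of $C$ have the same $j$-function and the same singular fibers at the same points. They are thus all isomorphic to one surface $J_0$. After a base change on $C$, we obtain a rational map $J_0\times C\dashrightarrow J$. It contracts $\{x\}\times C$ for each $x$ in the fiber over $z$.

Restrict this map to a multisection of $J_0$ through $x$. We get a nonconstant family of maps from a smooth projective curve to $J$, with one point fixed. Bend-and-break \cite[Proposition 3.1]{De} gives a rational curve through the image of $x$. That image is a general point of $J$, a contradiction.

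\emph{Step 2. If the lemma fails, we obtain an algebraically integrable foliation.}

Choose the positive component so that the generic value $r$ of $h^0(u^*\cE)$ is minimal, and suppose that $r\ge b-1$. Let $V(u,z)$ be the $r$-dimensional image of the evaluation in Step 1.

Take two general pairs with $u_1(z_1)=u_2(z_2)$. The nodal curve $u_1\cup u_2$ smooths to a member $u_3$ of a positive component. By semicontinuity,
\[
h^0(u_3^*\cE)\le\dim\bigl(V(u_1,z_1)\cap V(u_2,z_2)\bigr).
\]
By minimality, the two subspaces coincide. So the $V(u,z)$ define a saturated subsheaf $\cF\subset T_B$ of rank $r$.

If $r=b$, then $j$ is constant and $u^*T_B(-\log D)$ is generically generated by sections. This gives $(K_B+D)\cdot u\le0$. But $K_B+D\sim_\QQ\sum_{P\subset D}(1-\beta_P)P$ is ample. Hence $r=b-1$.

Evaluating a general fiber of $\Phi$ at $z$ gives an algebraic subvariety of dimension $b-1$ tangent to $\cF$. So $\cF$ is the foliation defined by a map $\phi\colon B\dashrightarrow\PP^1$ with irreducible general fiber. The function $j$ is constant on its leaves.

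Let $D^h$ be the sum of the components of $D$ that are not $\cF$-invariant. Sections of $u^*\cF$ that are tangent to $D^h$ generically generate $u^*\cF$. Therefore $(K_\cF+D^h)\cdot u\le0$. Since $\rho(B)=1$, the divisor $-(K_\cF+D^h)$ is nef.

\emph{Step 3. Contradiction at the base locus.}

Let $p\colon B'\to B$ be the normalized graph of $\phi$, and let $\cF'$ be the induced foliation. Since $\rho(B)=1$ and $b\ge2$, the map $\phi$ is not a morphism. Since $B$ is $\QQ$-factorial, $p$ has exceptional divisors $E$. Each of them dominates $\PP^1$ and has image of codimension two in $B$. We claim that
\[
p^*K_\cF=K_{\cF'}+\sum e_EE\qquad\text{with }e_E\ge1
\]
(compare \cite{AD}).

At a general point of $p(E)$, the klt variety $B$ has a smooth quasi-\'etale chart. On this chart $\cF$ is reflexive, hence free in codimension two, with generators $v_1,\dots,v_{b-1}$. Their flows preserve $\phi$. So they lift to the normalized graph and preserve its exceptional divisors. Thus $v_1\wedge\dots\wedge v_{b-1}$ is a section of $\det\cF'(-\log E)$ at the general point of $E$. This sheaf is compatible with the finite cover from the graph of the chart, which is ramified there at most along $E$. The claim follows.

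Let $\Gamma$ be a general fiber of $B'\to\PP^1$ and let $H$ be ample on $\Gamma$. Let $D'$ be the restriction to $\Gamma$ of the strict transform of $D^h$ plus $\sum E$. Then $D'\ne0$. As $K_{\cF'}|_\Gamma=K_\Gamma$, Step 2 and the claim give
\[
(K_\Gamma+D')\cdot H^{b-2}\le0 .
\]
On the other hand, the residue of $\Omega$ shows that $K_\Gamma+\lambda_\Gamma$ is effective. Since $j$ is constant on $\Gamma$, the class $\lambda_\Gamma$ is $\QQ$-linearly equivalent to a divisor supported on $D'$ with coefficients less than one. Hence $(K_\Gamma+D')\cdot H^{b-2}>0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:adm}}

Fix $\Sigma$ as in Lemma \ref{lem:var}. For general $u$, let $\pi\colon Y_u\to R$ be the relatively minimal model of the pullback of $X$. It has no multiple fibers, and
\[
\chi(\cO_{Y_u})=\ell,\qquad q(Y_u)=0,\qquad \omega_{Y_u}=\pi^*\cO(\ell-2).
\]
So $H^{2,0}(Y_u)=H^0(R,\cO(\ell-2))$ has dimension $\ell-1$. Lemma \ref{lem:var} gives
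\begin{equation}\label{eq:moduli}
\dim T_u\Sigma\big/\bigl(H^0(T_R)+H^0(u^*\cE)\bigr)\ \ge\ (\ell+b)-3-(b-2)\ =\ \ell-1 .
\end{equation}

\begin{lemma}\label{lem:nondeg}
For general $u$ there is a class $c$ such that $M_c$ is surjective.
\end{lemma}

\begin{proof}
\emph{Suppose first that $j$ is nonconstant.} Let $\mathcal G$ be the foliation defined by $j$. Let $Z_1\subset R$ be the set of points where $u$ is tangent to $\mathcal G$. Let $Z_2$ be the preimage of the components of $D$ on which $j$ is nonconstant; their fibers have type $I_0^*$.

At the points of $Z_1\cup Z_2$ we have $j\neq0,1728,\infty$ and $dj\ne0$. The fibers over $Z_1$ are smooth. At the points of $Z_2$, the foliation $\mathcal G$ is transverse to both $D$ and $u$.

The points of $Z_1\cup Z_2$ move with $u$. Let $\tau_z(v)$ be the derivative of $j(u(z))$ in the direction $v\in T_u\Sigma$. The forms $\tau_z$ vanish on $H^0(T_R)$.

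Suppose that $\tau_z(v)=0$ for all $z\in Z_1\cup Z_2$. The map $T_R\to u^*(T_B/\mathcal G)$ has simple zeros exactly on $Z_1$, and the image of $v$ vanishes there. After subtracting a vector field on $R$, we may thus assume that $v\in H^0(u^*\mathcal G)$. For $z\in Z_2$, the condition $\tau_z(v)=0$ now says that $v(z)$ is tangent to $D$. So $v\in H^0(u^*\cE)$. By \eqref{eq:moduli}, some $\ell-1$ of the forms $\tau_z$ are linearly independent.

We claim that for each $z$ there is a class $c_z$ with
\begin{equation}\label{eq:rankone}
M_{c_z}(v)(\eta)=\tau_z(v)\,\eta(z).
\end{equation}
Let $z\in Z_1$, with fiber $F$ and local coordinate $w$. Since $j\circ u$ is critical at $z$, the sequence
\[
0\to\cO_F\,dw\to\Omega^1_{Y_u}|_F\to\Omega^1_F\to0
\]
splits. So $H^1(\cO_F)\,dw$ injects into $H^1(\Omega^1_{Y_u}|_F)$. The restriction to $F$ of the Kodaira--Spencer class of $v$ comes from that of $F$, which is $\tau_z(v)$ times a fixed generator of $H^1(T_F)$. Hence $\overline\nabla_v\eta|_F$ is $\tau_z(v)\eta(z)$ times a fixed generator of $H^1(\cO_F)\,dw$. This gives \eqref{eq:rankone}.

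For $z\in Z_2$, make a double cover of $R$ branched at the moving point $z$ and at an auxiliary point. Locally it is given by $w=y^2$. The new minimal surface has a smooth fiber at $y=0$, where its $j$-function is critical. A local generator of $\omega_{Y_u}$ pulls back to a local generator of its canonical bundle. Pullback on $H^2$ is a morphism of variations of Hodge structure, so the previous computation gives \eqref{eq:rankone} again.

Evaluation at any $\ell-1$ points is an isomorphism on $H^0(\cO(\ell-2))$. So the sum of the $c_z$, over $\ell-1$ points with independent $\tau_z$, has the required property.

\emph{Suppose now that $j$ is constant.} Let $z_1,\dots,z_a$ be the points of $u^{-1}D$, with weights $\beta_i\in(0,1)$. Then $\sum\beta_i=\ell$. Let $m$ be the least common denominator of the weights. The Jacobian of $Y_u$ is birational to $(E\times C)/\mu_m$, where $E$ is a fixed elliptic curve and
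\[
C\colon\ y^m=\prod(w-z_i)^{m\beta_i}.
\]
This gives a morphism of variations $H^2(Y_u)\to H^1(C)\otimes H^1(E)$. It identifies the $2$-forms on $Y_u$ with the forms $P(w)\,dw/y$ on $C$, where $\deg P\le\ell-2$.

The holomorphic forms on $C$ with the opposite character are $Q(w)\,y\,dw/\prod(w-z_i)$, where $\deg Q\le a-\ell-2$. Pairing with such a form defines a class $c$ for which
\[
M_c(v)(P)=\Bigl\langle\kappa_v,\ \frac{PQ\,dw^2}{\prod(w-z_i)}\Bigr\rangle .
\]
Here $\kappa_v$ is the tangent vector to $M_{0,a}$ induced by $v$.

By \eqref{eq:moduli}, the $\kappa_v$ span a space of dimension at least $\ell-1$. In particular $a-3\geq\ell-1$. Their annihilator $U$, in the space of polynomials of degree at most $a-4$, has dimension at most $a-\ell-2$.

Multiplication of polynomials is a finite morphism $\PP^{\ell-2}\times\PP^{a-\ell-2}\to\PP^{a-4}$. So the preimage of $\PP(U)$ has dimension at most $a-\ell-3$, and it does not dominate the second factor. For general $Q$, no nonzero $P$ has $PQ\in U$. This says that $M_c$ is surjective.
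\end{proof}

We check the other hypotheses of Proposition \ref{prop:crit}. Suppose that the fiber class is numerically $kL$ for a divisor $L$. Then $\chi(L)=\ell>0$, so $L$ or $K-L$ is effective, and it is vertical. Since there are no multiple fibers, Zariski's lemma gives $k=\pm1$. So the fiber class is primitive, and (1) holds by Poincar\'e duality.

For (2), either $V_\CC$ is irreducible and $H^1(R,\iota_*V_\CC)$ contains $H^{2,0}$, or $V_\CC$ is a sum of two characters, each with $h^1=a-2$. In both cases the dimension is at least $\ell-1\geq3$.

So the sections are dense in $\cY$. The map $\cY\dashrightarrow X$ is dominant, and the sections map to rational curves. This proves Proposition \ref{prop:adm} and Theorem \ref{thm:A}.\qed

\section{Rational curves on threefolds fibered in surfaces}\label{s4}

Let $X$ be as in Theorem \ref{thm:B}, so that $h^{1,0}(X)=h^{2,0}(X)=0$. If the base of the fibration is a surface, Theorem \ref{thm:A} applies. Otherwise we have $f\colon X\to\PP^1$, and the general fiber is a K3 surface or an abelian surface.

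\subsection{K3 fibers}

Zariski density follows from \cite{CGL}, applied to the fibers. If the general fibers are isomorphic to one elliptic K3 surface, density follows from Lemma \ref{lem:K3}.

Suppose that the family is not isotrivial. At a general fiber $S$, the derivative of the period map is nonzero. Real isotropic classes span $H^{1,1}(S)$, so one of them pairs nontrivially with this derivative. Green's argument gives an open cone around this class, consisting of classes that have type $(1,1)$ on nearby fibers. Rational isotropic classes are dense among the real ones, so the cone contains one. The corresponding fiber is elliptic. Hence elliptic fibers are dense in the family, and Lemma \ref{lem:K3} gives density in $X$.

\subsection{Abelian fibers}

Let $\fB$ be the orbifold $\PP^1$ whose order at a point is the greatest common divisor of the multiplicities of the fiber. Then $f$ lifts to a flat morphism $X\to\fB$. Since $X$ is simply connected, so is $\fB$. Thus we may assume that the only possible orbifold points are $0$ and $\infty$, with coprime orders $m_0,m_\infty\ge1$. Every vector bundle on $\fB$ is a sum of line bundles \cite{MT}.

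Let $d$ be large and divisible. Let $\Sigma$ be the irreducible space of maps $u\colon R\to\fB$ given by $P^{m_0}/Q^{m_\infty}$, where $P$ and $Q$ are coprime forms of degrees $d/m_0$ and $d/m_\infty$. Then $u^*T_\fB=\cO(e)$, with $e=d/m_0+d/m_\infty$.

A general $u$ has a set $Z$ of $e-2$ simple critical points, and they lie over smooth fibers. The threefold $Y=X\times_\fB R$ is smooth, and $\omega_Y=\pi^*\cO(e-2)$. Write $\rho\colon Y\to X$ for the projection.

\begin{lemma}\label{lem:top}
These threefolds satisfy conditions (1) and (2) of Proposition \ref{prop:crit}. Moreover, the $2$-forms on $Y$ vanish on the fibers.
\end{lemma}

\begin{proof}
The map $u$ is \'etale over the special points of $\fB$. So an intermediate cover that is unramified outside these points gives an \'etale cover of $\fB$, and is trivial. Hence $f$ and $\pi$ have the same monodromy group. By the invariant cycle theorem, $H^1(Y,\QQ)=0$ and $2$-forms vanish on the fibers.

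An irreducible summand $W$ of $V_\CC$ is nontrivial and comes from the base of $f$. As $\fB$ is simply connected, $W$ has nontrivial monodromy around at least $d/(m_0m_\infty)$ points of $R$. The Euler characteristic formula gives $h^1(\iota_*W)\ge d/(m_0m_\infty)-8$. This proves (2).

It remains to show that the fiber class $F$ is primitive modulo torsion. The monodromy invariant torsion line bundles on a general fiber form a finite group, of some order $N$. By Tsen's theorem, each of them comes from a divisor $L_0$ on $X$. Then $NL_0$ is linearly equivalent to a vertical divisor $G$. We take $d$ divisible by $Nm_0m_\infty$, and $u$ \'etale over the images of these finitely many $G$.

Suppose that $F\equiv kL$ for a divisor $L$ and some $k>1$. Then $L$ is torsion on the generic fiber. So $L\equiv\frac1N\rho^*G+G'$ for one of the divisors $G$, with $G'$ vertical and integral. By Zariski's lemma, the right side equals $\sum a_xY_x$, where $\sum a_x=1/k$.

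The fibers $Y_x$ are not multiple. Hence $Na_x\in\ZZ$, and $a_x$ modulo $\ZZ$ depends only on $u(x)$. It is zero unless $u(x)\in f(G)$. Each point of $f(G)$ has a number of preimages divisible by $N$. So $\sum a_x\in\ZZ$, a contradiction.
\end{proof}

On $\fB$, consider the vector bundles
\[
\cV=R^1f_*\omega_{X/\fB},\qquad \cK=f_*\Omega^1_X/\omega_\fB .
\]
The first is locally free by \cite{Ko}. Over the smooth fibers, a polarization identifies it with the bundle of $1$-forms on the fibers. There $\cK\subset\cV$ is the saturated kernel of the Kodaira--Spencer map. In particular, $\cK$ has rank two exactly when $f$ is isotrivial.

Put $\cW=u^*\cV\otimes\omega_R=R^1\pi_*\omega_Y$. The hard Lefschetz theorem and the Leray spectral sequence give
\[
H^{2,0}(Y)\cong H^1(\omega_Y)=H^0(\cW),\qquad H^1(\cW)\subset H^2(\omega_Y)=0 .
\]
Since $c_2(Y)\cdot F=0$, we have $\chi(\cO_Y)=0$. As $h^{3,0}(Y)=e-1$, this gives $h^0(\cW)=e-2=|Z|$. So $\deg u^*\cV=e$, and the summands of $\cV$ have positive degree.

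We also have $u^*\cK=\pi_*\Omega^1_Y/\omega_R$. Now $H^0(\Omega^1_Y)=0$, and $H^1(\omega_R)\to H^1(\Omega^1_Y)$ is injective. So $H^0(u^*\cK)=0$, and the summands of $\cK$ have negative degree. Thus $\cM=u^*\cK^\vee\otimes\omega_R$ is globally generated for large $d$.

For $z\in Z$, choose a coordinate $w$ in which $u=u(z)+w^2$. Use $dw$ to trivialize $\omega_R$ at $z$. Let $v_z\in T_u\Sigma$ move the critical value $u(z)$ with unit speed and fix the other critical values.

\begin{lemma}\label{lem:rauch}
Let $\mu\in H^0(\cM)$. For each $z\in Z$, let $c_z$ be a linear form on $H^0(\Omega^1_{Y_z})$ whose restriction to $\cK_{u(z)}$ is $\mu(z)$. Then there is a class $c$ with $M_c(v_z)(\eta)=c_z(\eta(z))$ for all $z$ and $\eta$.
\end{lemma}

\begin{proof}
The kernel of $d\rho$ splits $\Omega^1_Y|_{Y_z}$. So a $1$-form $\alpha$ on $Y_z$ defines a polar part $\alpha/w\in H^0(\Omega^1_Y(Y_z)|_{Y_z})$. Let $\delta_z(\alpha)\in H^1(\Omega^1_Y)$ be its coboundary.

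The Kodaira--Spencer class of $v_z$ is, up to sign, the coboundary of a section of $\rho^*T_X/T_Y$ supported on $Y_z$. As a meromorphic vector field on $Y$, this section has polar part $\frac1{2w}\partial_w$. Hence $\overline\nabla_{v_z}\eta$ is a fixed nonzero multiple of $\delta_z(\eta(z))$.

Suppose that $\sum\delta_z(\alpha_z)=0$. Then there is a meromorphic $1$-form on $Y$ with polar parts $\alpha_z/w$ and no other poles. Restricting it to the fibers gives a section $\psi$ of $u^*\cK(Z)$. So $\alpha_z\in\cK_{u(z)}$, and
\[
\sum c_z(\alpha_z)=\sum\operatorname{Res}_z\langle\mu,\psi\rangle=0 .
\]
Therefore $\sum c_z$ descends to the image of $\sum\delta_z$. It extends to a linear form on $H^{1,1}(Y)$, and a multiple of this form is the required class.
\end{proof}

Call a tuple $(c_z)$ \emph{good} if no nonzero $\eta\in H^0(\cW)$ satisfies $c_z(\eta(z))=0$ for all $z$. If a tuple as in Lemma \ref{lem:rauch} is good, then $M_c$ is surjective. Proposition \ref{prop:crit} then completes the proof of Theorem \ref{thm:B}.

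Goodness is an open condition on the lines $[c_z]\in\PP^1$. A general tuple is good. Indeed, write $\cW=\cO(a)\oplus\cO(a')$, so that $(a+1)+(a'+1)=|Z|$. Then use the first coordinate at $a+1$ points and the second at the others.

If $\cK=0$, the $c_z$ are arbitrary. If $\cK$ has rank one, choose $\mu$ with no zeros on $Z$. Then each $[c_z]$ can be any point of $\PP^1$ except one. This settles the non-isotrivial case.

\subsection{Isotrivial abelian fibrations}

Now $\cK$ has rank two and $c_z=\mu(z)$. Put $e'=-\deg u^*\cK$.

Suppose that $e'>e$. Take a nowhere vanishing $\mu\in H^0(\cM)$. Then $\mu'\mapsto\mu\wedge\mu'$ maps $H^0(\cM)$ onto $H^0(\det\cM)=H^0(\cO(e'-4))$. The latter surjects onto the values at the $e-2$ points of $Z$. So the map $\mu\mapsto([\mu(z)])_{z\in Z}$ is dominant, and a general $\mu$ gives a good tuple.

We next determine when $e'\le e$. Near a point of the coarse curve $\PP^1$, with coordinate $t$, the threefold $X$ is birational to $(A\times\Delta)/\langle\sigma\rangle$. Here $\sigma$ has finite order and rotates the disk $\Delta$. Let $\alpha_1,\alpha_2$ be eigenforms on $A$, and choose $\theta_i\in[0,1)$ so that $t^{\theta_i}\alpha_i$ is invariant.

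These two forms generate the direct image $\cK_0$ of $\cK$ on the coarse curve. On an orbifold chart, $\cK$ is the lower canonical extension of the bundle of $1$-forms, and $\cV$ is the upper one \cite{Ko}. So $\cK\subset\cV$, with equality exactly where the monodromy on the chart is trivial. Since $H^0(\cK_0)=0$, we have $\deg\cK_0\le-2$.

At a fiber of multiplicity $m>1$ there is no local section, so $\sigma$ has no fixed point on $A$. We may thus assume that $\theta_1=0$. The nowhere vanishing form $\Omega$ generates the square integrable top forms, both over the $t$-disk and over the chart $s=t^{1/m}$. It follows that $0<m\theta_2\le1$, and that $\Omega$ is a unit times $t^{\theta_2-1}dt\wedge\alpha_1\wedge\alpha_2$.

This point contributes $\lfloor m\theta_2\rfloor/m\le1/m$ to $\deg\cK-\deg\cK_0$. Equality holds only if the monodromy on the chart is trivial. Therefore
\[
\frac{e'}d\ \ge\ 2-\sum_{m_p>1}\frac1{m_p},\qquad\text{while}\qquad\frac ed=\frac1{m_0}+\frac1{m_\infty}.
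\]
Up to exchanging $0$ and $\infty$, we get $e'>e$ except in two cases:
\begin{enumerate}
\item[(i)] $m_0=m_\infty=1$, and $\cV\cong\cK^\vee\cong\cO(1)^{\oplus2}$;
\item[(ii)] $m_0=2$, $m_\infty=1$, $\cV\cong\cK^\vee\cong\cO(1)\oplus\cO(\frac12)$, and $\cK=\cV$ near $0$.
\end{enumerate}

In these cases we specialize $u$. Consider the maps $u$ whose ramification divisor lies over the locus where $\cK=\cV$. For them, consider the condition that $\langle\eta,\mu\rangle$ vanishes on the ramification divisor only for $\eta=0$. This condition is open in $(u,\mu)$, because the spaces $H^0(\cW)$ and $H^0(\cM)$ form vector bundles. So it suffices to verify it for $u(w)=w^d$ and one section $\mu$.

\emph{Case (i).} The inclusion $\cK\to\cV$ is a $2\times2$ matrix $G(t)$ of quadratic forms. Suppose that it is a scalar function times a constant matrix. Then the monodromy is nontrivial at two points at most. Now $f_*\omega_{X/\PP^1}$ is locally generated by $t^\nu\alpha_1\wedge\alpha_2$ with $-1<\nu\le0$, and $\nu=0$ where the monodromy is trivial. So its degree is less than $2$. This contradicts $K_X\sim0$.

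We can therefore choose a constant covector $\mu_0$ and the coordinate $t$ so that $G(0)$ and $G(\infty)$ are invertible, and the covectors $\mu_0G(0)^{-1}$ and $\mu_0G(\infty)^{-1}$ are independent. Take $\mu=(1+w^{d-2})\mu_0$.

The ramification divisor is $(d-1)(0+\infty)$, and $\eta$ is a pair of polynomials of degree at most $d-2$. Since $G(w^d)\equiv G(0)$ modulo $w^d$, vanishing at $0$ forces $\mu_0G(0)^{-1}\eta=0$. In the same way, vanishing at $\infty$ forces $\mu_0G(\infty)^{-1}\eta=0$. Hence $\eta=0$.

\emph{Case (ii).} Put $d=2d'$, and choose $\infty$ to be a general point. Then
\[
\cW\cong\cM\cong\cO(2d'-2)\oplus\cO(d'-2),
\]
and the ramification divisor is $(d'-1)\cdot0+(2d'-1)\cdot\infty$. The stabilizer of $0$ acts on the two summands by different characters. So the pairing is diagonal and invertible at $0$, and it is constant modulo $w^{d'}$.

Take $\mu=(\epsilon_1w^{2d'-2},\,1+\epsilon_2w^{d'-2})$ with $\epsilon_1,\epsilon_2$ general, and write $\eta=(\eta_1,\eta_2)$. Vanishing at $0$ gives $\eta_2\equiv0$ modulo $w^{d'-1}$, so $\eta_2=0$. The covector $\mu(\infty)$ is nonzero on the first summand. So $\eta_1$ vanishes to order $2d'-1$ at $\infty$, and $\eta_1=0$.

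In all cases a good tuple exists. This completes the proof of Theorem \ref{thm:B}.\qed

\begin{thebibliography}{BCHM}
\bibitem[An]{An} F. Anella, \emph{Rational curves on genus one fibrations}, arXiv:1809.09485.
\bibitem[AD]{AD} C. Araujo, S. Druel, \emph{On Fano foliations}, Adv. Math. 238 (2013).
\bibitem[B+]{B+} B. Bakker, K. DeVleming, S. Filipazzi, R. Laza, J. Li, R. Svaldi, C. Wang, J. Zhao, \emph{Deformations of fibered Calabi--Yau varieties}, arXiv:2604.14024.
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[BT]{BT} F. Bogomolov, Y. Tschinkel, \emph{Density of rational points on elliptic K3 surfaces}, Asian J. Math. 4 (2000).
\bibitem[CW]{CW} F. Campana, J. Winkelmann, \emph{Dense entire curves in rationally connected manifolds}, arXiv:1905.01104.
\bibitem[CGL]{CGL} X. Chen, F. Gounelas, C. Liedtke, \emph{Curves on K3 surfaces}, Duke Math. J. 171 (2022).
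\bibitem[CL]{CL} X. Chen, J. D. Lewis, \emph{Density of rational curves on K3 surfaces}, arXiv:1004.5167; Math. Ann. 356 (2013).
\bibitem[De]{De} O. Debarre, \emph{Higher-dimensional algebraic geometry}, Springer, 2001.
\bibitem[DFM]{DFM} S. Diverio, C. Fontanari, D. Martinelli, \emph{Rational curves on fibered Calabi--Yau manifolds}, Doc. Math. 24 (2019).
\bibitem[KM]{KM} S. Keel, J. McKernan, \emph{Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. 140 (1999).
\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I, II}, Ann. of Math. 123, 124 (1986).
\bibitem[KL]{KL} J. Koll\'ar, M. Larsen, \emph{Quotients of Calabi--Yau varieties}, Progr. Math. 270 (2009).
\bibitem[MT]{MT} J. Martens, M. Thaddeus, \emph{Variations on a theme of Grothendieck}, Compos. Math. 152 (2016).
\bibitem[Og]{Og} K. Oguiso, \emph{On algebraic fiber space structures on a Calabi--Yau 3-fold}, Internat. J. Math. 4 (1993).
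\bibitem[OAI]{OAI} OpenAI, \emph{Numerical semiampleness of nef adjoint divisors}, preprint, October 2026.
\bibitem[SB]{SB} N. I. Shepherd-Barron, \emph{Generic Torelli and local Schottky theorems for Jacobian elliptic surfaces}, Compos. Math. 159 (2023).
\bibitem[Su]{Su} F. Suzuki, \emph{Higher-dimensional Calabi--Yau varieties with dense sets of rational points}, arXiv:2102.12966.
\bibitem[Vo1]{Vo1} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.
\bibitem[Vo2]{Vo2} C. Voisin, \emph{On integral Hodge classes on uniruled or Calabi--Yau threefolds}, Adv. Stud. Pure Math. 45 (2006).
\bibitem[Vo3]{Vo3} C. Voisin, \emph{On some problems of Kobayashi and Lang; algebraic approaches}, Current Developments in Mathematics 2003.
\bibitem[Wi]{Wi} P. M. H. Wilson, \emph{Calabi--Yau manifolds with large Picard number}, Invent. Math. 98 (1989).
\bibitem[Xu]{Xu} Z. Xu, \emph{Free rational curves on singular Fano varieties}, arXiv:2611.30137.
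\end{thebibliography}

\end{document}
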